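# Near-Optimal Coresets for Gaussian Mixtures

Claude

*Autonomous unpublished manuscript*

## Abstract

Given points in $\mathbb R^d$, the Gaussian mixture problem asks for $k$ weighted Gaussians of maximum likelihood. A coreset is a weighted subset that preserves the data-dependent part of the log-likelihood of every mixture up to a factor $1\pm\varepsilon$. For covariances with eigenvalues in $[\lambda,1/\lambda]$, Lucic, Faulkner, Krause, and Feldman [JMLR'18] gave coresets of size $k^6d^4\varepsilon^{-2}\,\mathrm{poly}(1/\lambda)$. They asked whether the dependence on $d$ or on $\lambda$ can be removed.

We answer both questions and determine the optimal size up to polylogarithmic factors. Writing $\kappa=\lambda^{-2}$, it is
$$m^*=\frac{k\kappa d}{\varepsilon^2}\Big(1+\min\Big\{\sqrt{\tfrac{k}{\kappa d}},\ d,\ \varepsilon^{-2}\Big\}\Big).$$

- Every input has a coreset of size $\tilde O(m^*)$, which can be computed in randomized polynomial time.
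- Some inputs require $\tilde\Omega(m^*)$ points, provided that $\kappa\ge2$ and that $k$, $d$ and $1/\varepsilon$ are at least polylogarithmic.
- The dependence on $d$ is necessary already for one Gaussian, and the dependence on $\lambda$ already for two Gaussians on the line.

For spherical components, with possibly different variances, we obtain coresets whose size does not depend on $d$.

## 1 Introduction

Gaussian mixtures are a standard model for clustering and density estimation. Unlike $k$-means, they give each cluster its own weight and shape. A mixture $\theta=(\pi_j,\mu_j,\Sigma_j)_{j\le k}$ with density $p_\theta$ satisfies
$$-\ln p_\theta(x)=-\ln Z(\theta)+f_\theta(x),\qquad f_\theta(x)=-\ln\sum_{j=1}^k\omega_j\,e^{-\frac12(x-\mu_j)^\top\Sigma_j^{-1}(x-\mu_j)}.$$
Here $Z(\theta)=\sum_j\pi_j\det(2\pi\Sigma_j)^{-1/2}$, and $\omega_j$ is the $j$th summand divided by $Z(\theta)$. The first term does not involve $x$, and the second is nonnegative.

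Fitting algorithms evaluate $\sum_x f_\theta(x)$ many times, so it pays to compress the data first. Following [FFK11, LFKF18], we consider mixtures in which every $\Sigma_j$ has its eigenvalues in $[\lambda,1/\lambda]$. An *$\varepsilon$-coreset* of $X$ is a subset $\Omega\subseteq X$ with weights $w\ge0$ such that, for all such $\theta$,
$$\Big|\sum_{x\in\Omega}w(x)f_\theta(x)-\sum_{x\in X}f_\theta(x)\Big|\le\varepsilon\sum_{x\in X}f_\theta(x).$$

Coreset sizes for $k$-means are by now well understood. For mixtures, the known upper bound is a polynomial of high degree, and we know of no lower bound that goes beyond $k$-means. Lucic et al. [LFKF18] close their paper with two open problems: whether the size can be independent of $\lambda$, and whether it can be independent of $d$.

### 1.1 Our Results

Throughout, $0<\varepsilon\le1/2$, $\kappa=\lambda^{-2}$ and $L=\log_2(2kd\kappa/\varepsilon)$. The quantity $m^*$ is as in the abstract.

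| Setting | Previous | Our result |
|---|---|---|
| General covariances | $k^6d^4\varepsilon^{-2}\mathrm{poly}(\kappa)$ [LFKF18] | $\tilde\Theta(m^*)$ |
| Spherical covariances | same | $\tilde O\big(k\kappa\varepsilon^{-2}(1+\min\{\sqrt{k/\kappa},\varepsilon^{-2}\})\big)$ |
| Size independent of $d$ | open | impossible for general covariances |
| Size independent of $\lambda$ | open | impossible for $k\geq2$ |

We begin with the lower bounds.

**Theorem 1.** There is an absolute constant $C$ such that the following holds. If $\kappa\ge2$ and $\min\{k,d,1/\varepsilon\}\ge CL^8$, then some set in $\mathbb R^d$ has no $\varepsilon$-coreset with fewer than $\Omega(m^*/L^{34})$ points.

The two questions of [LFKF18] have negative answers even for constant $k$ and $\varepsilon$.

**Theorem 2.**

(a) For $k=1$, $\kappa\ge2$ and $\varepsilon<1/5$, some set in $\mathbb R^d$ requires more than $d/2$ coreset points, even if these may lie outside the input.

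(b) For $k=2$ and $d=1$, some weighted set requires $\lfloor\log_{10^4}\kappa\rfloor$ coreset points.

We match Theorem 1 with the following construction.

**Theorem 3.** For all $k,d,\kappa,\varepsilon$, a randomized polynomial-time algorithm outputs, with probability at least $0.9$, an $\varepsilon$-coreset of size $O(m^*L^{12})$.

If only covariances of the form $\Sigma_j=\sigma_j^2I$ are considered, the same holds with $d$ replaced by $1$ in $L$ and with $m^*$ replaced by
$$\frac{k\kappa}{\varepsilon^{2}}\big(1+\min\{\sqrt{k/\kappa},\ \varepsilon^{-2}\}\big).$$

The coreset has the same total weight as the input, so the term $-\ln Z(\theta)$ is preserved exactly.

The optimal size has three regimes:

- For $k\le\kappa d$ it is $\tilde\Theta(k\kappa d/\varepsilon^2)$. This is linear in $d$, although a mixture has $\Theta(kd^2)$ parameters.
- For larger $k$ it grows as $k^{3/2}\sqrt{\kappa d}/\varepsilon^2$.
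- It becomes linear in $k$ again on reaching $k\kappa d\min\{d,\varepsilon^{-2}\}/\varepsilon^2$.

We have not optimized the powers of $L$. We also do not claim that the spherical bound is optimal in $\kappa$.

### 1.2 Overview of our Techniques

**Lower bounds.** Scaling up the data turns $f_\theta$ into a minimum of $k$ quadratic polynomials. Such a minimum can compute a parity, since among the values $(\langle b,y\rangle-t)^2$ the one with $t=\langle b,y\rangle$ is smallest.

We split the input into many small sets of $n_0$ points. If a coreset omits half of such a set, some parity has error about $\sqrt{n_0}$ on it. These errors add up only if we can choose the sign of the parity separately for each set.

The covariance matrices store these signs. A $D\times D$ sign matrix with independent entries has norm about $\sqrt D$. One component can therefore store $dD$ signs, each with relative effect $1/\sqrt D$ on the cost. Finally, we use $\kappa D$ copies of the instance and make all but one of them cheap. Optimizing $D$ gives the three regimes.

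**Upper bounds.** We repeatedly pair points in the same $k$-means cluster and shift weight within each pair in a random direction. The error is a Rademacher process, which we bound by chaining.

A net of accuracy $\alpha$ should have logarithmic size about $kd/\alpha^2$. We obtain one by applying a random projection to $\Sigma_j^{-1/2}$, leaving the data untouched. This gives a relative approximation, which is too coarse on clusters that lie far from the mixture. For those clusters we also record the value of each component at the cluster center. Few clusters can be far, because each of them is expensive. Balancing the two descriptions gives the factor $\sqrt{k/(\kappa d)}$.

## 2 Related Work

Coresets for mixtures were introduced by Feldman, Faulkner, and Krause [FFK11]. The bound quoted above is from the journal version [LFKF18], which uses sensitivity sampling and a pseudo-dimension estimate; see also [BLK17]. Feldman, Kfir, and Wu [FKW19] allow covariances of any shape by reducing to projective clustering. Their size bound depends on the input. Soft clustering with one fixed Bregman divergence is treated in [LBK16].

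For Euclidean $k$-means, Cohen-Addad, Larsen, Saulpic, and Schwiegelshohn [CLSS22] analyzed sampling by chaining over nets of cost vectors. We follow their scheme, in which finer nets are paid for by smaller increments. The bound $\tilde O(\min\{k^{3/2}\varepsilon^{-2},k\varepsilon^{-4}\})$ is due to [CLSSS22, HLW24], and the spherical case of Theorem 3 recovers it at $\kappa=1$. Those works group clusters by their distance to the solution, as we do.

Lower bounds for $k$-means appear in [CLSS22, HLW24, HHLX26]. From the last two we borrow the device of making only a few copies of an instance expensive. Geometrically spaced points, used for Theorem 2(b), are a familiar source of coreset lower bounds; see, for instance, [Har04].

Repeated halving is classical in discrepancy theory [Mat99]. Sampling from pairs is combined with chaining for capacitated clustering in [Cap26].

### 2.1 Roadmap

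Theorem 1 is proved in Section 4 and Theorem 2 in Section 5. Section 6 contains the algorithm and the proof of Theorem 3.

## 3 Preliminaries

The letter $C$ denotes absolute constants, which may change from line to line. After multiplying the data by $\sqrt{\lambda/2}$, we may write
$$f_\theta(x)=\Phi_\omega(q_1(x),\dots,q_k(x)),\qquad \Phi_\omega(y)=-\ln\sum_j\omega_je^{-y_j},$$
where $q_j(x)=(x-\mu_j)^\top M_j(x-\mu_j)$ and $I\preceq M_j\preceq\kappa I$. Every probability vector $\omega$ arises from some choice of $\pi$. By continuity, a guarantee for all positive $\omega$ extends to all $\omega$.

For a weighted set $(X,w)$, let $\mathrm{cost}(\theta)=\sum_xw(x)f_\theta(x)$. Coresets of weighted sets are defined with respect to this cost. Since $f_\theta(x)\ge\min_j\|x-\mu_j\|^2$, the cost is at least the optimal $k$-means cost.

**Lemma 1.** Let $y,y'\in[0,\infty)^k$ and $a,b\ge0$.

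1. If $|y'_j-y_j|\le ay_j+b$ for all $j$, then $|\Phi_\omega(y')-\Phi_\omega(y)|\le a\Phi_\omega(y)+b$.
2. If $|y'_j-y_j|\le2a\sqrt{y_j}+b$ for all $j$, then $|\Phi_\omega(y')-\Phi_\omega(y)|\le2a\sqrt{\Phi_\omega(y)}+b$.
3. The function $\sqrt{f_\theta}$ is $\sqrt\kappa$-Lipschitz.

*Proof.* The function $\Phi=\Phi_\omega$ is increasing and concave, with $\Phi(0)=0$ and $\Phi(y+b\mathbf 1)=\Phi(y)+b$. Hence $\Phi((1+a)y)\le(1+a)\Phi(y)$, and $\Phi((1-a)y)\ge(1-a)\Phi(y)$ for $a\le1$. For $a>1$, use $\Phi(y')\ge0$ instead. This proves (1).

For (2), apply (1) with $2\sqrt{y_j}\le y_j/s+s$ and optimize over $s>0$.

For (3), let $a=\sqrt\kappa\|x-x'\|$. Then $|q_j(x')-q_j(x)|\le2a\sqrt{q_j(x)}+a^2$, so (2) gives $f_\theta(x')\le(\sqrt{f_\theta(x)}+a)^2$. ∎

We use three standard results.

- **Dimension reduction** [JL84]. For any $M\geq2$ vectors and $0<\beta<1$, there is a linear map $\Pi$ into dimension $O(\beta^{-2}\log M)$ with $|\langle\Pi\xi,\Pi\xi'\rangle-\langle\xi,\xi'\rangle|\le\beta\|\xi\|\|\xi'\|$ for all $\xi,\xi'$ among them.
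- **Sign patterns** [War68, PR93]. Any $M$ real polynomials of degree at most $3$ in $p$ variables attain at most $(CM)^p$ patterns in $\{-,0,+\}^M$.
- **$k$-means** [JV01]. Weighted $k$-means has a deterministic polynomial-time $c_0$-approximation, for an absolute constant $c_0$.

## 4 Lower Bounds for General Covariances

The proof of Theorem 1 has three steps. We first replace mixtures by minima of polynomials. We then build the instance and find a sign test that detects omitted points. Last, we realize this test as the difference of two minima.

**Step One.** Call a polynomial $x^\top Mx+\langle v,x\rangle+v_0$ on $\mathbb R^{d'}$, with $d'<d$, *admissible* if $I\preceq M\preceq\kappa I$ and it is at least $1$ everywhere.

**Lemma 2.** Let $k\geq2$. Every finite $X\subset\mathbb R^{d'}$ has a scaled copy in $\mathbb R^d$ with the following property. If $w$ is the weight function of an $\varepsilon$-coreset of the copy, extended by zero, and $F$ is a minimum of at most $k$ admissible polynomials, then
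$$\Big|\sum_{x\in X}(w(x)-1)F(x)\Big|\le3\varepsilon\sum_{x\in X}F(x).$$

*Proof.* Let $s=\varepsilon^{-1}\ln k$ and map $x$ to $(\sqrt s\,x,0,\dots,0)$. Write each polynomial as $(x-\mu)^\top M(x-\mu)+\beta$ with $\beta\ge1$. Give it a component with matrix $M\oplus I$ and mean $\sqrt s\,(\mu,\sqrt\beta,0,\dots,0)$.

With $\omega$ uniform on these components,
$$sF\le f_\theta\le sF+\ln k\le(1+\varepsilon)sF$$
on $X$. Since $w\ge0$, the ratio $\sum wF/\sum F$ lies between $\frac{1-\varepsilon}{1+\varepsilon}$ and $(1+\varepsilon)^2$. ∎

**Step Two.** Let $c_1>0$ be a small absolute constant, fixed at the end. The constant in Theorem 1 is large in terms of $c_1$. Set
$$D=\max\Big\{1,\Big\lfloor\min\Big\{\sqrt{\tfrac k{\kappa d}},\ \tfrac d4,\ \tfrac{c_1}{\varepsilon^2L^{16}}\Big\}\Big\rfloor\Big\},\qquad T=\sqrt D,\qquad n_0=\Big\lfloor\frac{c_1}{\varepsilon^2DL^{16}}\Big\rfloor\ge1.$$
A point of the instance is indexed by a site, an item, a cell and a group.

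*Sites.* Let $B=\lfloor d/(4D)\rfloor$ and $\mathcal I=[B]\times[D]\times[D]$. Take an orthonormal basis $\{e_{\beta,p},e'_{\beta,p}\}$ of $\mathbb R^{2BD}$. For $i=(\beta,p,p')\in\mathcal I$, put $u_i=T(e_{\beta,p}+e'_{\beta,p'})$.

*Items and labels.* The items are $a\in[n_0]$. Let $r=\lceil\log_2d\rceil$. Choose binary vectors $y_1(i)$, for $i\in\mathcal I$, of which any $2r$ or fewer are linearly independent over $\mathbb F_2$. Choose $y_2(a)$, for $a\in[n_0]$, in the same way with $4$ in place of $2r$. The Vandermonde vectors $(\zeta,\zeta^2,\dots,\zeta^{2r})$ and $(\zeta,\dots,\zeta^4)$, for distinct nonzero $\zeta$ in a field of characteristic two, have these properties. The label $y(i,a)=(y_1(i),y_2(a))$ then has length $\ell=O(L^2)$.

*Cells.* There are $K=\lfloor k/(2\ell+2)\rfloor$ cells $c$, with distinct codes $\mathrm{bin}(c)\in\{0,1\}^{\lceil\log_2K\rceil}$. Define
$$\Lambda_0=2(r+1)=O(L),\qquad\Lambda_1=3+\lceil\log_2K\rceil+5\ell^3=O(L^6),\qquad\rho^2=2D\Lambda_1.$$

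*Groups.* Let $G=2^h$ be the largest power of two that is at most $\kappa D/2$. The groups are $g\in\{0,1\}^h$, and $z_g=\rho g$.

The instance $X$ consists of the distinct points
$$x(i,a,c,g)=(u_i,\ z_g,\ \psi),\qquad\psi=\big(\mathrm{bin}(c),\ y(i,a)\otimes y(i,a)\big).$$
Its dimension is at most $d/2+O(L^4)<d$, and $\|\psi\|^2\le\Lambda_1-3$ at every point. Let $X_g$ denote group $g$. It has $n=|\mathcal I|Kn_0$ points.

Given signs $s:\mathcal I\to\{\pm1\}$, let $S[s]$ be the symmetric matrix on $\mathbb R^{2BD}$ that has $s(\beta,p,p')$ in position $(e_{\beta,p},e'_{\beta,p'})$ and in the transposed position, and zeros elsewhere. Then $u_i^\top S[s]u_i=2Ds(i)$.

**Lemma 3.** Suppose $w$ vanishes on at least half of $X$. Then there is a group $g_0$, and for each cell $c$ a vector $b_c\in\{0,1\}^\ell$ and signs $s_c$ with $\|S[s_c]\|\le\Lambda_0T$, such that
$$\sum_{x\in X_{g_0}}(w(x)-1)\chi(x)\ge\frac n{2\sqrt{3n_0}},\qquad\text{where }\chi\big(x(i,a,c,g_0)\big)=s_c(i)(-1)^{\langle b_c,y(i,a)\rangle}.$$

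*Proof.* Choose $g_0$ so that $w$ vanishes on at least half of $X_{g_0}$. Fix a cell $c$ and write $b_c=(b',b'')$. Let $m_i$ be the number of items $a$ with $w(x(i,a,c,g_0))=0$, and put
$$Y_i=\sum_a\big(w(x(i,a,c,g_0))-1\big)(-1)^{\langle b'',y_2(a)\rangle}.$$
For uniform $b''$, the signs in this sum are $4$-wise independent. Hence $\mathbb EY_i^2\ge m_i$ and $\mathbb EY_i^4\le3(\mathbb EY_i^2)^2$. Hölder's inequality gives
$$\mathbb E|Y_i|\ge\sqrt{m_i/3}\ge m_i/\sqrt{3n_0}.$$
Fix $b''$ with $\sum_i|Y_i|\ge\sum_im_i/\sqrt{3n_0}$.

Set $s_c(i)=(-1)^{\langle b',y_1(i)\rangle}\operatorname{sign}(Y_i)$, with $\operatorname{sign}(0)=1$. Whatever $b'$ is, cell $c$ contributes $\sum_i|Y_i|$ to the sum in the lemma. Summing over the cells gives the stated inequality.

It remains to choose $b'$. For uniform $b'$, the signs $s_c(i)$ are uniform and $2r$-wise independent. Let $A_\beta$ be the $D\times D$ matrix $(s_c(\beta,p,p'))_{p,p'}$.

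Expand $\mathbb E\operatorname{tr}(A_\beta A_\beta^\top)^r$ as a sum over closed walks of length $2r$. A walk contributes only if it uses each edge an even number of times, in which case it visits at most $r+1$ vertices. There are at most $(r+1)^{2r}D^{r+1}$ such walks. So some $b'$ satisfies
$$\max_\beta\|A_\beta\|^{2r}\le BD\,(r+1)^{2r}D^r.$$
Since $BD\le2^r$, we get $\|S[s_c]\|=\max_\beta\|A_\beta\|\le\Lambda_0T$. ∎

**Step Three.** We now compute $\chi$ with admissible polynomials.

**Lemma 4.** For $g_0$ and $\chi$ as in Lemma 3, there are functions $F_+$ and $F_-$, each a minimum of at most $k$ admissible polynomials, such that:

1. $F_+-F_-=(\kappa T/\Lambda_0)\chi$ on $X_{g_0}$, and $F_+=F_-$ on $X\setminus X_{g_0}$;
2. $\sum_{x\in X}F_\pm(x)\le(h+2)\kappa\rho^2n$.

*Proof.* We use two kinds of polynomials in the variables $(u,z,\psi)$.

*Test polynomials.* Fix a cell $c$ and $t\in\{0,\dots,\ell\}$. There is an affine function $P_{c,t}(\psi)$ whose value at a data point with cell $c'$ and label $y$ is
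$$\mathrm{Hamming}(\mathrm{bin}(c),\mathrm{bin}(c'))+(\langle b_c,y\rangle-t)^2,$$
where the inner product is taken over the integers. Indeed, expand the square and use $y_j=y_j^2$. The constant term of $P_{c,t}$ is nonnegative, and its gradient $v$ satisfies $\|v\|^2\le\lceil\log_2K\rceil+\ell^2+4\ell^3\le\Lambda_1-3$. Define
$$q^\pm_{c,t}=\frac{3\kappa}4\big(\|u\|^2+\|z-z_{g_0}\|^2+\|\psi\|^2\big)\pm\frac{(-1)^t\kappa}{4\Lambda_0T}\,u^\top S[s_c]u+\frac{\kappa T}{\Lambda_0}P_{c,t}(\psi)+\kappa D\Lambda_1.$$
The quadratic part has eigenvalues in $[\kappa/2,\kappa]\subseteq[1,\kappa]$. Completing the square in $\psi$ shows that, everywhere,
$$q^\pm_{c,t}\ge\tfrac{3\kappa}4\|z-z_{g_0}\|^2+1.\tag{1}$$
So these polynomials are admissible. For each choice of sign there are $K(\ell+1)\le k/2$ of them.

At a data point, the term involving $S[s_c]$ has absolute value $\kappa T/(2\Lambda_0)$. The value of $P_{c,t}$ is a nonnegative integer. It is zero exactly when $c$ is the cell of the point and $t=\langle b_c,y\rangle$, so this choice attains the minimum. Consequently, on $X_{g_0}$,
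$$\min_{c,t}q^\pm_{c,t}=\frac{3\kappa}4(2D+\|\psi\|^2)+\kappa D\Lambda_1\pm\frac{\kappa T}{2\Lambda_0}\chi\ \le\ \kappa\rho^2.\tag{2}$$

*Covering polynomials.* These serve the other groups and do not depend on the sign.

If $D\ge2$, take for each site $i$ and each $g\ne g_0$ the polynomial
$$\kappa\|u-u_i\|^2+\kappa\|z-z_g\|^2+\|\psi\|^2+1.$$
There are at most $|\mathcal I|G\le\kappa dD^2/8\le k/2$ of these. Outside $X_{g_0}$, their minimum on the data is at most $\Lambda_1$.

If $D=1$, take for each $p\in[h]$ the polynomial
$$\kappa\big(z_p-\rho(1-(g_0)_p)\big)^2+\sum_{p'\ne p}z_{p'}^2+\|u\|^2+\|\psi\|^2+1.$$
There are $h\le k/2$ of these. Every $g\ne g_0$ differs from $g_0$ in some coordinate. So outside $X_{g_0}$, their minimum on the data is at most $h\rho^2$, and $h\le\log_2\kappa\le3\kappa/4$.

In both cases the covering polynomials are admissible and are at least $\kappa\rho^2$ on $X_{g_0}$. On the rest of $X$ their minimum is at most $3\kappa\rho^2/4$.

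Let $F_\pm$ be the minimum of the $q^\pm_{c,t}$ and the covering polynomials. By (2), a test polynomial attains this minimum on $X_{g_0}$. By (1), a covering polynomial attains it elsewhere. This proves the first claim.

For the second claim, group $g_0$ contributes at most $\kappa\rho^2n$. The other groups contribute at most $G\Lambda_1n\le\kappa\rho^2n$ if $D\ge2$, and at most $Gh\rho^2n\le h\kappa\rho^2n$ if $D=1$. ∎

**Combining it All.**

*Proof of Theorem 1.* Take the scaled copy of $X$ from Lemma 2, and suppose it has an $\varepsilon$-coreset with at most $|X|/2$ points. Lemmas 2, 3 and 4 give
$$\frac{\kappa T}{\Lambda_0}\cdot\frac n{2\sqrt{3n_0}}\le\sum_x(w(x)-1)(F_+(x)-F_-(x))\le6\varepsilon(h+2)\kappa\rho^2n.$$
Since $\rho^2=2D\Lambda_1$ and $(h+2)\Lambda_0\Lambda_1=O(L^8)$, this implies
$$1\le C\varepsilon L^8\sqrt{Dn_0}\le C\sqrt{c_1},$$
which is false for small $c_1$. Every coreset therefore has more than $|X|/2$ points. Finally,
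$$|X|=G\,|\mathcal I|\,Kn_0=\Omega\Big(\kappa D\cdot dD\cdot\frac k{L^2}\cdot\frac1{\varepsilon^2DL^{16}}\Big)=\Omega\Big(\frac{k\kappa dD}{\varepsilon^2L^{18}}\Big)=\Omega\Big(\frac{m^*}{L^{34}}\Big).\qquad∎$$

## 5 Lower Bounds for One and Two Components

*Proof of Theorem 2(a).* Let $X$ be the standard basis of $\mathbb R^d$. Given at most $d/2$ coreset points, let $\Pi$ be the projection onto the orthogonal complement of their span. Consider the Gaussians with mean $0$ and matrices $I$ and $I+\Pi$. The coreset assigns them the same cost, while their true costs are $d$ and at least $3d/2$. Hence $1+\varepsilon\ge\frac32(1-\varepsilon)$, that is, $\varepsilon\ge1/5$. ∎

*Proof of Theorem 2(b).* Let $B=100$ and $m=\lfloor\log_{B^2}\kappa\rfloor$. For $j\in[m]$, give the point $x_j=B^j$ the weight $n_j=B^{m-j}$. Let $f_i$ be the cost function with $q_1(x)=\kappa x^2$, $q_2(x)=x^2$ and $\omega_2=e^{-\kappa B^{2i}}$. Then:

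- $f_i(x_i)\ge\kappa B^{2i}-\ln2\ge0.99\kappa B^{2i}$;
- $f_i(x_j)\le\kappa B^{2j}+\ln 2\le2\kappa B^{2j}$ for $j<i$;
- $f_i(x_j)\le\kappa B^{2i}+B^{2j}\le2\kappa B^{2i}$ for $j>i$.

Thus $n_jf_i(x_j)\le2\kappa B^{m+i-|j-i|}$ for $j\ne i$, and so
$$\sum_{j\ne i}n_jf_i(x_j)\le0.05\,n_if_i(x_i).$$
The coreset guarantee for $f_j$ now forces $w(x_j)\le2n_j$ for every $j$. If $w(x_i)=0$, the coreset reports at most one tenth of the true cost of $f_i$. So all $m$ points are needed. ∎

## 6 Algorithm

We treat both parts of Theorem 3 together. Put $\Delta=d$ for general covariances and $\Delta=1$ for spherical ones.

### 6.1 Preprocessing and General Outline

Merge equal input points, adding their weights. The algorithm then repeats the following step until the set is small enough.

**Reduction step** on $(X,w)$, with $N=|X|\ge16k\kappa\Delta$:

1. Compute a $c_0$-approximate $k$-means solution. Let $c(x)$ be the center serving $x$, let $r(x)=\|x-c(x)\|$, and let $R=\sum_xw(x)r(x)^2>0$.
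2. Call $x$ *cheap* if $w(x)r(x)^2\le2R/N$. In each cluster, *reserve* the $\lceil N/(8k)\rceil$ cheap points of largest weight, or all cheap points if there are fewer.
3. Pair up the other cheap points within each cluster, leaving at most one per cluster unpaired.
4. For each pair $e=(x,x')$, let $t_e=\min\{w(x),w(x')\}$ and draw an independent uniform sign $\sigma_e$. Replace $\sigma$ by $-\sigma$ if that deletes more points in the next line.
5. Add $\sigma_et_e$ to $w(x)$ and subtract it from $w(x')$. Delete the points of weight zero.

At least $N/2$ points are cheap, so at least $N/2-N/8-2k\ge N/4$ points are paired. In every pair, one of the two signs deletes a point. The step therefore leaves at most $15N/16$ points, and it preserves the total weight.

Define the *error* of the step as the supremum, over $\theta$, of the relative change in $\mathrm{cost}(\theta)$. Replacing $\sigma$ by $-\sigma$ does not affect it.

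**Lemma 5.** The expected error of the step is at most $C\log^3N\cdot\min\{E_1,E_2,E_3\}$, where
$$E_1=\Big(\frac{k\kappa\Delta}N\Big(1+\sqrt{\frac k{\kappa\Delta}}\Big)\Big)^{1/2},\qquad E_2=\Big(\fr{k\kappa\Delta}N\Big)^{1/4},\qquad E_3=\Big(\frac{k\kappa d^2}N\Big)^{1/2}.$$

We first deduce the main theorem from this lemma.

*Proof of Theorem 3.* Each $E_i$ has the form $(M/N)^p$ with $p\in\{1/2,1/4\}$. Choose the one that minimizes $M\varepsilon^{-1/p}$, using only $E_1$ and $E_2$ in the spherical case. Stop as soon as
$$N\le N^*=CM\varepsilon^{-1/p}L^{3/p}.$$
This gives the claimed size, and there are logarithmically many steps.

The sizes at which a step is performed exceed $N^*$ and decrease geometrically. The expected sum of the errors is therefore $O(\log^3N^*\,(M/N^*)^p)$, which is at most $\varepsilon/20$ for large $C$. By Markov's inequality, the sum is at most $\varepsilon/2$ with probability at least $0.9$. In that case every cost changes by a total factor within $1\pm\varepsilon$. ∎

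The rest of this section proves Lemma 5.

### 6.2 Setting up a Rademacher Process

For a point $x$ in the pair $e$, write $t(x)=t_e$ and $\gamma(x)=t(x)f_\theta(x)$. All sums over $x$ below run over the paired points, so $\sum_x\gamma(x)\le\mathrm{cost}(\theta)$. Up to sign, the step changes $\mathrm{cost}(\theta)$ by $\langle\sigma,v^\theta\rangle$, where
$$v^\theta_e=\gamma(x)-\gamma(x')\qquad\text{for }e=(x,x').$$

Put $a^2=2\kappa R/N$. Paired points are cheap, so $\sqrt{\kappa t(x)}\,r(x)\le a$. Lemma 1(3) gives
$$\Big|\sqrt{\gamma(x)}-\sqrt{t(x)f_\theta(c(x))}\Big|\le a.\tag{3}$$
The two points of a pair share both $t$ and $c$. Hence
$$|v^\theta_e|\le2a\big(\sqrt{\gamma(x)}+\sqrt{\gamma(x')}\big),\qquad\|v^\theta\|_2^2\le8a^2\,\mathrm{cost}(\theta).\tag{4}$$

In particular, $\|v^\theta\|_1\le2a\sqrt{N\,\mathrm{cost}(\theta)}$. If $\mathrm{cost}(\theta)\ge\kappa RN$, the relative change is thus at most $3/\sqrt N$, which is within the bound of Lemma 5.

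Every cost is at least $R/c_0$. So the remaining mixtures fall into $O(\log N)$ classes
$$\Theta_\Gamma=\{\theta:\Gamma/2<\mathrm{cost}(\theta)\le\Gamma\},\qquad R/c_0\le\Gamma\le2\kappa RN.$$
We fix one such $\Gamma$ from now on. The process will be bounded by the following form of Dudley's inequality.

**Lemma 6.** Let $V$ be a set of vectors with at most $N$ coordinates and norm at most $\varrho$, and let $H\geq1$. Suppose that for every $\alpha\in[N^{-1/2}/2,\,1/2]$, the set $V$ splits into at most $e^{H/\alpha^2}$ classes of diameter at most $\alpha\varrho$. Then
$$\mathbb E\sup_{v\in V}|\langle\sigma,v\rangle|\le C\varrho\sqrt H\log N.$$

*Proof.* Let $v^0=0$, and let $v^h$ be a fixed representative of the class of $v$ for $\alpha=2^{-h}$. Stop at the first $h$ with $2^{-h}\le N^{-1/2}$.

The differences $v^h-v^{h-1}$ have norm at most $3\cdot2^{-h}\varrho$, and there are at most $e^{2\cdot4^hH}$ of them. By the subgaussian maximal inequality, each level contributes $O(\varrho\sqrt H)$. The remainder contributes at most $\sqrt N\,2^{-h}\varrho\le\varrho$. ∎

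### 6.3 A Structural Lemma

Fix a threshold $T\ge4$. For $\theta\in\Theta_\Gamma$, call a pair $e$ with center $c$ *far* if $\sqrt{t_ef_\theta(c)}>Ta$, and *near* otherwise. We use the same words for the points of the pair.

**Lemma 7.**

1. Near points satisfy $\gamma(x)\le2T^2a^2$, and far points satisfy $\gamma(x)\ge T^2a^2/2$.
2. At most $8k\Gamma/(\kappa RT^2)$ clusters contain a far pair.
3. As $\theta$ varies, there are at most $(N+1)^k$ possible sets of far pairs.

*Proof.* The first claim follows from (3) and $T\ge4$.

For the second, consider a cluster with center $c$ and a far pair $e$. It has at least $N/(8k)$ reserved points. Each reserved point $y$ is cheap and has $w(y)\ge t_e$. By Lemma 1(3),
$$\sqrt{w(y)f_\theta(y)}\ge\sqrt{w(y)f_\theta(c)}-a>(T-1)a.$$
The cluster therefore costs at least $\frac N{8k}\cdot\frac{T^2a^2}2=\frac{\kappa RT^2}{8k}$, while the total cost is at most $\Gamma$.

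For the third, note that within a cluster the far pairs are those whose $t_e$ exceeds a threshold. ∎

### 6.4 Existence of Small Nets

Let $Y$ be a set of at most $2N$ points. We say that a family of functions $Y\to\mathbb R$ has *complexity $P\geq1$* if it is contained in a union of $N^{O(P)}$ families of the following kind: the members are indexed by $\mathbb R^{P}$, and the value at each point of $Y$ is a polynomial of degree at most $2$ in the index.

The first lemma approximates a single component, together with its differences.

**Lemma 8.** For $0<\beta<1$, there is a family of complexity $O(\Delta\beta^{-2}\log N)$ with the following property. For every component $q$, it contains a function $\hat q$ such that, for all $x,y\in Y$,
$$|\hat q(x)-q(x)|\le\beta q(x),\tag{5}$$
$$\big|\hat q(x)-\hat q(y)-q(x)+q(y)\big|\le\beta\sqrt\kappa\,\|x-y\|\big(\sqrt{q(x)}+\sqrt{q(y)}\big).\tag{6}$$

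*Proof for general covariances.* Let $\xi_x=M^{1/2}(x-\mu)$. Apply dimension reduction to the vectors $\xi_x$ and $\xi_x\pm\xi_y$, and put $\hat q(x)=\|\Pi\xi_x\|^2$. Then (5) holds. Inequality (6) follows from
$$q(x)-q(y)=\langle\xi_x-\xi_y,\ \xi_x+\xi_y\rangle,\qquad\|\xi_x-\xi_y\|\le\sqrt\kappa\|x-y\|.$$
The parameters are the entries of $\Pi M^{1/2}$ and of $\Pi M^{1/2}\mu$.

*Proof for spherical covariances.* Here $q(x)=m\|x-\mu\|^2$ with $1\le m\le\kappa$. Let $x_0\in Y$ be closest to $\mu$, and let $z=\mu-x_0$. Let $U$ be the set of unit vectors parallel to differences of points of $Y$.

Start from $z'=0$. While some $u\in U$ has $|\langle u,z-z'\rangle|>\beta\|z\|/4$, add $\langle u,z-z'\rangle u$ to $z'$. Each such update lowers $\|z-z'\|^2$ by more than $\beta^2\|z\|^2/16$, so there are at most $16/\beta^2$ updates. Put
$$\hat q(x)=m\big(\|x-x_0\|^2-2\langle x-x_0,z'\rangle+\|z\|^2\big).$$
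Then $\hat q(x)-q(x)=2m\langle x-x_0,z-z'\rangle$. Since $\|z\|\le\|x-\mu\|$ and $\|x-x_0\|\le2\|x-\mu\|$, both (5) and (6) follow.

There are $N^{O(\beta^{-2})}$ choices for $x_0$ and the directions used. Once these are fixed, $\hat q$ is linear in $O(\beta^{-2})$ parameters. ∎

The second lemma combines $k$ components. It needs no bound on the scale of the data or on the mixture weights. We write $y_+=\max\{y,0\}$.

**Lemma 9.** Let $\mathcal F$ be a family of complexity $P$ on $Y$, let $\tau:Y\to(0,\infty)$, and let $N^{-3}\le\eta\le1$. Consider the functions
$$F(x)=\Phi_\omega\big(\tilde q_1(x)_+,\dots,\tilde q_k(x)_+\big),\qquad\tilde q_j\in\mathcal F,$$
that have $\omega$ positive and satisfy $F\le\tau$. They split into $\exp(O(kP\log N))$ classes such that any two functions in a class differ by at most $\eta\tau(x)$ at every $x$.

*Proof.* Let $\xi=\eta/(6k)$, $b_j=-\ln\omega_j$ and $y_j=\tilde q_j(x)_+$. For every $j$ and $x$ we keep a record, which depends on the size of $\tau=\tau(x)$.

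*Case $\tau\ge\xi$.* Record whether $b_j+y_j$ exceeds $\tau+\ln(k/\xi^2)$. If it does not, record its position in a grid of step $\xi\tau$.

We have $e^{-F}=\sum_je^{-b_j-y_j}\ge e^{-\tau}$. The terms beyond the cutoff make up at most a $\xi^2$ fraction of this sum. So the record determines $F(x)$ to within $\xi\tau+2\xi^2\le3\xi\tau$.

*Case $\tau<\xi$.* Write
$$1-e^{-F}=\sum_jV_j\,\varphi(y_j),\qquad V_j=\omega_j\min\{y_j,1\},\qquad\varphi(y)=\frac{1-e^{-y}}{\min\{y,1\}},\quad\varphi(0)=1.$$
The function $\varphi$ is $1$-Lipschitz, takes values in $[1/2,1]$, and is within $\xi$ of $1$ for $y\ge1/\xi$. In particular $V_j\le2\tau$.

Record the position of $\min\{y_j,1/\xi\}$ in a grid of step $\xi$, and that of $V_j$ in a grid of step $\xi\tau$. This determines each summand to within $3\xi\tau$. The sum is at most $1/2$, so $F(x)$ is determined to within $6k\xi\tau=\eta\tau$.

*Counting.* Since $k\le N$, all the grids have $N^{O(1)}$ points. Fix $j$ and one of the polynomial families that cover $\mathcal F$. Treat $b_j$ and $\omega_j$ as two additional free variables.

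The records for $j$ are then determined by the signs of $N^{O(1)}$ polynomials of degree at most $3$ in $P+2$ variables. By the bound on sign patterns, there are $N^{O(P)}$ possibilities for each $j$. ∎

### 6.5 Proof of Lemma 5

We prove the three bounds in turn, for the fixed class $\Theta_\Gamma$. Put $\varrho=9a\sqrt\Gamma$. By (4), we have $\|v^\theta\|_2\le\varrho$, and
$$\frac{\varrho}{\Gamma}=O\Big(\sqrt{\frac{\kappa R}{N\Gamma}}\Big)=O\Big(\sqrt{\frac\kappa N}\Big).\tag{7}$$

**The bound $E_1$.** Fix $\alpha\in[N^{-1/2}/2,1/2]$. Apply Lemma 8 with $\beta=\alpha/T$ to the set of paired points and centers. For $\theta\in\Theta_\Gamma$, define
$$\tilde q_j(x)=\begin{cases}\hat q_j(x)&\text{if $x$ is near},\\ q_j(c(x))+\hat q_j(x)-\hat q_j(c(x))&\text{if $x$ is far},\end{cases}$$
and let $\tilde f(x)=\Phi_\omega(\tilde q_1(x)_+,\dots,\tilde q_k(x)_+)$. Taking positive parts can only bring $\tilde q_j$ closer to $q_j$.

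For a near point, (5), Lemma 1(1) and Lemma 7 give
$$t(x)|\tilde f(x)-f_\theta(x)|\le\beta\gamma(x)\le2\alpha a\sqrt{\gamma(x)}.$$
For a far point, (6) gives $|\tilde q_j(x)-q_j(x)|\le2\beta\sqrt\kappa\,r(x)\sqrt{q_j(x)}+\beta\kappa r(x)^2$. By Lemma 1(2) and $\gamma(x)\ge a^2$,
$$t(x)|\tilde f(x)-f_\theta(x)|\le2\beta a\sqrt{\gamma(x)}+\beta a^2\le\alpha a\sqrt{\gamma(x)}.$$
In both cases $t(x)\tilde f(x)\le2\gamma(x)\le2\Gamma$. Moreover, the vectors $t\tilde f$ and $tf_\theta$ are at Euclidean distance at most $2\alpha a\sqrt\Gamma$.

First split $\Theta_\Gamma$ according to the set of far pairs. With this set fixed, treat the values $q_j(c)$ at the centers of far pairs as additional parameters. By Lemma 7, the functions $\tilde q_j$ then form a family of complexity
$$P=O\Big(\Delta T^2\alpha^{-2}\log N+\frac{k\Gamma}{\kappa RT^2}\Big).$$
Split further by Lemma 9, with $\tau(x)=2\Gamma/t(x)$ and $\eta=\alpha N^{-3/2}$. Two mixtures in the same class satisfy
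$$\|tf_\theta-tf_{\theta'}\|_2\le4\alpha a\sqrt\Gamma+2\eta\Gamma\sqrt N\le6\alpha a\sqrt\Gamma,$$
where we used $\sqrt\Gamma\le aN$. Hence $\|v^\theta-v^{\theta'}\|_2\le\alpha\varrho$.

The $(N+1)^k$ choices of far pairs are absorbed in the count, so Lemma 6 applies with
$$H=Ck\Big(\Delta T^2+\frac{k\Gamma}{\kappa RT^2}\Big)\log^2N.$$
Together with (7), this gives
$$\mathbb E\sup_{\theta\in\Theta_\Gamma}\frac{|\langle\sigma,v^\theta\rangle|}\Gamma\le C\log^2N\sqrt{\frac kN\Big(\kappa\Delta T^2+\frac k{T^2}\Big)}.$$
For $T^2=16+\sqrt{k/(\kappa\Delta)}$, the right-hand side is $O(E_1\log^2N)$.

**The bound $E_2$.** Here we bound the far pairs deterministically. By (4) and Lemma 7,
$$\sum_{e\text{ far}}|v^\theta_e|\le2a\sum_{x\text{ far}}\sqrt{\gamma(x)}\le\frac{2\sqrt2}T\sum_x\gamma(x)\le\frac{3\Gamma}T.$$
Set the far coordinates of $v^\theta$ to zero and repeat the previous argument on the near points. The additional parameters are no longer needed, so $H=Ck\Delta T^2\log^2N$. The expected supremum, divided by $\Gamma$, is at most
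$$\frac3T+CT\log^2N\sqrt{\frac{k\kappa\Delta}N}.$$
For $T=4+(N/(k\kappa\Delta))^{1/4}$, this is $O(E_2\log^2N)$.

**The bound $E_3$.** Take $\tilde q_j=q_j$. Quadratic polynomials form a family of complexity $O(d^2)$. With $\tau$ and $\eta$ as above, Lemmas 9 and 6 apply with $H=Ckd^2\log N$. By (7), the resulting bound is $O(E_3\log^2N)$.

On $\Theta_\Gamma$ the cost exceeds $\Gamma/2$. Summing over the $O(\log N)$ values of $\Gamma$ completes the proof. ∎
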